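\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Cs}{$C^*$-al\-ge\-bra}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}

\title{Nuclear $C^*$-algebras without\\ locally finite nuclear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

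\begin{document}
\maketitle

\begin{abstract}
We show that a nuclear \Cs{} need not have locally finite nuclear dimension. One counterexample is of type I, is residually finite dimensional, and is generated by a unitary and a projection. We also prove that a simple \Cs{} with locally finite nuclear dimension is either stably finite or purely infinite. R\o rdam's simple nuclear \Cs{} with a finite and an infinite projection is therefore another counterexample. It also follows that properly infinite unital \Cs s with locally finite nuclear dimension are $K_1$-injective.
\end{abstract}

\section{Introduction}

The joint spectrum of $n$ commuting self-adjoint elements is a subset of $\R^n$. So in a commutative \Cs{}, however large its spectrum may be, any finite set lies in a subalgebra of finite dimension. A \Cs{} is said to have \emph{locally finite nuclear dimension} if an approximate form of this is true: every finite set is arbitrarily close to some subalgebra of finite nuclear dimension. No bound is placed on the dimensions of these subalgebras, and this makes the condition a weak one. It holds for all separable approximately subhomogeneous algebras, \cite{NW}, including the exotic ones of Villadsen, and it holds for all Kirchberg algebras, \cite{MS}.

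Winter introduced the condition in \cite{Win}, as the standing hypothesis of his theorem that purity implies $\mathcal Z$-stability. It implies nuclearity, and the converse has been an open problem since then. To our knowledge, no nuclear \Cs{} was known to fail the condition. Recent work has removed it from Winter's theorem, \cite{OAI-Cuntz}, but this does not tell us whether it was a restriction in the first place. There are three natural versions of the problem. Does every separable nuclear \Cs{} have locally finite nuclear dimension? Is this true for the simple ones? Is it true for those of type I? We answer all three in the negative.

The simple case follows from a comparison theorem. Suppose that $A$ has locally finite nuclear dimension, that $p\in A$ is a properly infinite projection, and that $p$ lies in the ideal generated by a positive element $a$. We show that $p\precsim a$ (Theorem~\ref{thm:local}). Consequently, a simple \Cs{} with locally finite nuclear dimension is stably finite or purely infinite. Winter and Zacharias proved this dichotomy for finite nuclear dimension, \cite[Theorem 5.4]{WZ}. R\o rdam showed in \cite{Ror} that it fails for a certain simple nuclear \Cs, which therefore does not have locally finite nuclear dimension. We also deduce that the question of Blanchard, Rohde and R\o rdam, \cite{BRR}, whether properly infinite \Cs s are $K_1$-injective, has a positive answer within this class. In general the answer has just been shown to be negative, \cite{K1}.

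Our method uses notions from the paper \cite{RR} of Robert and R\o rdam. They obtain comparison from divisibility, and they distinguish between two kinds of divisibility. An algebra is weakly divisible if it is generated, as an ideal, by a given number of cones over $M_2(\C)$, and it is decomposable if it contains pairwise orthogonal full elements. In \cite[Section 6]{RR} they use tensor powers to improve weak divisibility, and from this they derive the Corona Factorization Property. For our theorem we need decomposability. If $\dn(B)\le m$, then Robert's theorem from \cite{Rob} reduces the comparison of $p$ with $a$ to finding $m+1$ orthogonal pieces of $a$, each of which generates an ideal containing $p$. Such pieces are easy to find when $B$ is simple. But the finite dimensional approximants of a simple algebra need not be simple, and they may have elementary subquotients.

This puts them outside the reach of the closest earlier results. Robert and Tikuisis, \cite{RT}, produce almost full orthogonal elements in algebras of finite nuclear dimension, but they exclude simple purely infinite quotients, and these are the quotients that concern us. The theorem in \cite{OAI-char} requires that the central sequence algebra has no characters, and the theorem in \cite{OAI-wpi} requires weak pure infiniteness. Both hypotheses fail in the presence of an elementary subquotient. In Section~\ref{sec:tensor} we show that a tensor power turns weak divisibility into decomposability one representation at a time, so that characters do no harm. In Section~\ref{sec:central} we obtain the required weak divisibility from finite nuclear dimension, and Section~\ref{sec:comparison} contains the comparison theorem and its consequences.

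The example of type I is given in Section~\ref{sec:typeI}, and it can be read independently of Sections~\ref{sec:tensor}--\ref{sec:comparison}. It acts on a field of Hilbert spaces of varying dimension over a compact convex set. Fields of this kind go back to Dixmier and Douady, \cite{DD}, and in \cite[Section 9]{RR} they are combined with a fixed point argument to obstruct proper infiniteness. We combine one with a degree argument to obstruct finite dimension. The resulting algebra is an extension of a commutative algebra by an approximately subhomogeneous one.

Our examples are either simple or stably finite. We have not been able to produce one that is both, see Question~\ref{q:open}.

\section{Preliminaries}

Ideals are closed and two-sided. We write $a\precsim b$ for Cuntz subequivalence of positive elements, and $\langle a\rangle$ for the class of $a$ in the Cuntz semigroup. Recall that $\|a-b\|<\ep$ implies $(a-\ep)_+\precsim b$. A non-zero projection $p$ is \emph{properly infinite} if $2\langle p\rangle\le\langle p\rangle$. A projection $p$ lies in the ideal generated by $a\ge0$ if and only if $p=\sum_{i=1}^L r_i^*ar_i$ for some finite set of elements $r_i$. In that case $\langle p\rangle\le L\langle a\rangle$, and $p$ also lies in the ideal generated by $(a-\eta)_+$ for some $\eta>0$. A simple \Cs{} $A$ is \emph{stably finite} if $A\otimes\cK$ contains no infinite projection.

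We fix a free ultrafilter $\omega$ on $\N$. Ultraproducts are denoted by $\prod_\omega$, and we regard $B$ as a subalgebra of its ultrapower $B_\omega$.

Let $\iota\in C_0((0,1])$ be the identity function. Every completely positive contractive (c.p.c.) order zero map $\theta\colon B\to C$ has the form $\theta(b)=\Theta(\iota\otimes b)$ for a $^*$-homomorphism $\Theta\colon C_0((0,1])\otimes B\to C$, see \cite{WZ0}. The irreducible representations of $C_0((0,1])\otimes B$ are the maps $f\otimes b\mapsto f(s)\pi(b)$, where $s\in(0,1]$ and $\pi$ is irreducible. In particular, if $F$ is finite dimensional and $\theta\colon F\to C$ is c.p.c.\ of order zero, then
\begin{equation}\label{eq:blocks}
\|\theta(x)\|=\max_E\;\|\theta(1_E)\|\,\|x1_E\|,\qquad x\in F,
\end{equation}
where $E$ runs over the simple summands of $F$.

\begin{definition}[Winter]
A \Cs{} $A$ has \emph{locally finite nuclear dimension} if for every finite set $\cF\subseteq A$ and every $\ep>0$ there is a sub-\Cs{} $B\subseteq A$ such that $\dn(B)<\infty$ and $\mathrm{dist}(a,B)<\ep$ for all $a\in\cF$.
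\end{definition}

\noindent The facts about nuclear dimension that we need are contained in the next two results. For the first, see Section 2, Theorem 5.4 and Proposition 3.2 of \cite{WZ}.

\begin{proposition}[Winter--Zacharias]\label{prop:WZ}
Let $B$ be a \Cs{} with $\dn(B)\le m$.
\begin{enumerate}
\item The hereditary subalgebras and the quotients of $B$, its unitization, and its matrix algebras have nuclear dimension at most $m$. Each countable subset of $B$ lies in a separable subalgebra of nuclear dimension at most $m$. Moreover, $C(\T)\otimes B$ has finite nuclear dimension.
\item If $B=C(Y)$ with $Y$ compact and metrizable, then $\dim(Y)\le m$.
\item If $B$ is separable and simple and contains an infinite projection, then $B$ is purely infinite.
\item If $B$ is separable and unital, then there are finite dimensional \Cs s $F_k=F_k^{(0)}\oplus\cdots\oplus F_k^{(m)}$, c.p.c.\ maps $\psi_k\colon B\to F_k$, and maps $\varphi_k\colon F_k\to B$ that are c.p.c.\ of order zero on each $F_k^{(c)}$, such that for all $a,b\in B$,
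\[
\|\varphi_k\psi_k(b)-b\|\to0,\qquad \|\psi_k(a)\psi_k(b)-\psi_k(1)\psi_k(ab)\|\to0 .
\]
\end{enumerate}
\end{proposition}

\begin{theorem}[Robert, \cite{Rob}]\label{thm:Robert}
Suppose that $\dn(B)\le m$, and let $x,y_0,\dots,y_m\in\Cu(B)$. If for each $j$ there is $L_j\in\N$ such that $(L_j+1)x\le L_jy_j$, then $x\le y_0+\cdots+y_m$.
\end{theorem}

\noindent By (i) above, locally finite nuclear dimension passes from $A$ to $M_n(A)$ and to $C(\T,M_n(A))$.

The following two lemmas are essentially known. The first is a version of the multiplicative domain argument of \cite{KW}, in the form in which it is used in \cite[Section 2]{RT}.

\begin{lemma}\label{lm:central}
In the setting of Proposition~\ref{prop:WZ} (iv), put $F=\prod_\omega F_k$, and let $\psi\colon B\to F$ and $\varphi\colon F\to B_\omega$ be the induced maps. If $e$ is a central projection in $F$, then
\[
\varphi(e\psi(b))=\varphi(e\psi(1))\,b=b\,\varphi(e\psi(1)),\qquad b\in B.
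\]
\end{lemma}

\begin{proof}
The map $\psi$ has order zero, so $\psi(b)=\Psi(\iota\otimes b)$ for a $^*$-homomorphism $\Psi$. Put $\chi(b)=\Psi(\iota^{1/2}\otimes b)$. Then $\chi(a)^*\chi(b)=\psi(a^*b)$. Equip the algebraic tensor product $F\odot B_\omega$ with the semi-inner product $\langle x\otimes a,x'\otimes a'\rangle=a^*\varphi(x^*x')a'$. Since $\varphi\psi$ is the inclusion of $B$, the vector $\zeta=\chi(b)\otimes1-\chi(1)\otimes b$ satisfies
\[
\langle\zeta,\zeta\rangle=b^*b-b^*b-b^*b+b^*b=0 .
\]
Hence $0=\langle e\chi(1)\otimes1,\zeta\rangle=\varphi(e\psi(b))-\varphi(e\psi(1))b$. The other identity follows by taking adjoints.
\end{proof}

\begin{lemma}\label{lm:product}
Let $D_1,\dots,D_T$ be pairwise commuting unital sub-\Cs s of $B(H)$ that together generate an irreducible \Cs{} $C$. If $\rho_t$ is a state on $D_t$ for each $t$, then there is a state $\rho$ on $C$ such that $\rho(d_1\cdots d_T)=\prod_t\rho_t(d_t)$ whenever $d_t\in D_t$.
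\end{lemma}

\begin{proof}
The center of $D_t''$ commutes with $C$, so $D_t''$ is a factor. Let $C_t$ be the \Cs{} generated by $D_t,\dots,D_T$. As $C_{t+1}$ commutes with the factor $D_t''$, the multiplication map $D_t\odot C_{t+1}\to C_t$ is injective, and so the norm of $C_t$ dominates the minimal tensor norm, see \cite[Section IV.4]{Tak}. The product of a state on $D_t$ and a state on $C_{t+1}$ therefore extends to $C_t$. Now use downward induction on $t$.
\end{proof}

\section{Orthogonal elements in tensor powers}\label{sec:tensor}

A contraction $y$ with $y^2=0$ is the same thing as a $^*$-homomorphism from the cone over $M_2(\C)$. Suppose that we have $m+1$ such contractions, of which at least one is large in a given representation, but that we do not know which one. From many commuting copies of them we shall build a single self-adjoint element whose spectrum almost fills an interval. The mechanism is the law of large numbers for product states, which is familiar from the theory of mean field models.

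For a family $y=(y_{c,t})$ of contractions, indexed by $0\le c\le m$ and $1\le t\le T$, we put
\begin{equation}\label{eq:statistic}
x_t(y)=\frac1{m+1}\sum_{c=0}^m y_{c,t}^*y_{c,t},\qquad
S_c(y)=\frac1T\sum_{t=1}^T y_{c,t}^*y_{c,t},\qquad
h(y)=\sum_{c=0}^m S_c(y)^2 .
\end{equation}

\begin{proposition}\label{prop:tensor}
Let $m\ge0$ and $K\ge1$ be integers, and let $0<\gamma\le1$. There are an integer $T\ge1$ and continuous functions $g_1,\dots,g_K\colon\R\to[0,1]$, with $g_ig_j=0$ for $i\ne j$, such that the following holds. Let $y=(y_{c,t})$ be a family of contractions in a unital \Cs{} $C$, and suppose that
\begin{enumerate}
\item $y_{c,t}^2=0$ for all $c$ and $t$,
\item $y_{c,t}$ commutes with $y_{d,s}$ and with $y_{d,s}^*$ whenever $s\ne t$,
\item $\|x_1(y)x_2(y)\cdots x_T(y)\|\ge\gamma^T$.
\end{enumerate}
Then $\|g_j(h(y))\|=1$ for $j=1,\dots,K$.
\end{proposition}

\begin{proof}
Put $\ell=\gamma^2/4$. Choose $\delta>0$ and pairwise orthogonal continuous functions $g_j\colon\R\to[0,1]$ of period $\ell$, each of which equals $1$ on some closed interval of length $2\delta$. Choose $T$ such that $2(m+1)/\sqrt T\le\delta$.

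Let $y$ be given. Write $x_t$, $S_c$ and $h$ for the elements in \eqref{eq:statistic}, and put $a_{c,t}=y_{c,t}^*y_{c,t}$. Let $D_t$ be generated by $1$ and $y_{0,t},\dots,y_{m,t}$. We may assume that the $D_t$ generate $C$. After passing to an irreducible representation in which the norm in (iii) is attained, we may also assume that $C$ is irreducible.

We have $\prod_t\|x_t\|\ge\gamma^T$. By the inequality between the arithmetic and geometric means,
\[
\gamma\;\le\;\frac1T\sum_{t=1}^T\|x_t\|\;\le\;\frac1{m+1}\sum_{c=0}^m\;\frac1T\sum_{t=1}^T\|a_{c,t}\| .
\]
So there is an index $d$ such that $T^{-1}\sum_t\|a_{d,t}\|\ge\gamma$. Since $y_{d,t}$ is nilpotent, $a_{d,t}$ is not invertible. Hence there are states $\alpha_t$ and $\beta_t$ on $D_t$ with
\[
\alpha_t(a_{d,t})=\|a_{d,t}\|,\qquad \beta_t(a_{d,t})=0 .
\]
For $s\in[0,1]$, let $\rho_s$ be the product of the states $s\alpha_t+(1-s)\beta_t$, as provided by Lemma~\ref{lm:product}. Put $v_c(s)=\rho_s(S_c)$ and $v(s)=(v_0(s),\dots,v_m(s))\in[0,1]^{m+1}$.

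The function $v$ is affine, and $v_d(1)-v_d(0)\ge\gamma$. The continuous function $f(s)=|v(s)|^2$ therefore satisfies
\[
f(0)+f(1)-2f(1/2)=\tfrac12|v(1)-v(0)|^2\ge\gamma^2/2 .
\]
It follows that the range of $f$ contains a closed interval of length $\ell$.

Fix $s$, and let $\xi$ be the cyclic vector in the GNS representation of $\rho_s$. For fixed $c$, the elements $a_{c,1},\dots,a_{c,T}$ are uncorrelated in this state, and each has variance at most $1$. Thus $\|(S_c-v_c(s))\xi\|\le1/\sqrt T$, and
\[
\|(h-f(s))\xi\|\le\sum_{c=0}^m\|(S_c+v_c(s))(S_c-v_c(s))\xi\|\le\frac{2(m+1)}{\sqrt T}\le\delta .
\]
So $f(s)$ lies within distance $\delta$ of the spectrum of $h$. Given $j$, periodicity allows us to choose $s$ such that $g_j=1$ on $[f(s)-\delta,f(s)+\delta]$. This shows that $\|g_j(h)\|=1$.
\end{proof}

\begin{remark}
Let $D$ be a unital \Cs{} without characters. By \cite[Corollary 5.4]{RR}, $D$ is generated as an ideal by finitely many square zero contractions. The proposition, applied in each irreducible representation, then gives $K$ pairwise orthogonal full elements in a finite tensor power of $D$. For such $D$ much more is known, since the infinite minimal tensor power is $\mathcal Z$-stable when $D$ is separable, \cite{OAI-char}. What matters for us is that the proposition makes no assumption about the representations in which (iii) fails.
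\end{remark}

\section{Central divisibility}\label{sec:central}

Throughout this section $B$ is a separable unital \Cs{} with $\dn(B)\le m$, and $p\in B$ is a properly infinite projection. A unital representation $\pi$ of $B$ is called \emph{admissible} if $\pi(p)\ne0$. For $b\in B$ we put
\[
\nu(b)=\inf\{\|\pi(b)\| : \pi\text{ is admissible}\}.
\]
If $b$ is positive and $\nu(b)>\eta$, then $p$ lies in the ideal generated by $(b-\eta)_+$. Indeed, otherwise a faithful representation of the quotient by that ideal would be admissible.

Given a finite set $\cF\subseteq B$ and $\ep>0$, let $Y(\cF,\ep)$ be the set of contractions $y\in B$ such that $\|y^2\|<\ep$ and $\|[y,b]\|<\ep$ for all $b\in\cF$.

\begin{lemma}\label{lm:many}
For every $\cF$ and $\ep$ there are finitely many elements $y_1,\dots,y_n\in Y(\cF,\ep)$ such that $\max_i\|\pi(y_ip)\|>1/2$ for every admissible $\pi$.
\end{lemma}

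\begin{proof}
Let $J_0$ be the ideal generated by the elements $(|yp|-1/2)_+$ with $y\in Y(\cF,\ep)$. If $p\in J_0$, then $p$ lies in the ideal generated by finitely many of these elements, and the lemma follows. Suppose that $p\notin J_0$. By Zorn's lemma there is an ideal $J\supseteq J_0$ that is maximal among those not containing $p$. Write $\bar b$ for the image of $b$ in $B/J$. We reach a contradiction by finding $y\in Y(\cF,\ep)$ with $\|\bar y\bar p\|>1/2$.

Every non-zero ideal of $B/J$ contains $\bar p$, so the ideal $I$ generated by $\bar p$ is simple. It is purely infinite by Proposition~\ref{prop:WZ} (i) and (iii). Kirchberg's absorption theorem, \cite{KP}, gives
\[
I\cong I\otimes\cO_\infty\otimes\cO_\infty\otimes\cdots .
\]
Let $w_k$ be the multiplier of $I$ given by $s_1s_2^*$ in the $k$th copy of $\cO_\infty$. Then $w_k^2=0$, and for each $x\in I$ we have $\|[w_k,x]\|\to0$ and $\|w_kx\|\to\|x\|$.

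From a quasicentral approximate unit of $I$, choose a positive contraction $e$ such that $\|e\bar p\|>1/2$ and $\|[e,\bar b]\|<\ep$ for $b\in\cF$. Since $e$, $\bar be$ and $e\bar p$ belong to $I$, the element $v=w_ke$ satisfies
\[
\|v^2\|<\ep,\qquad \|[v,\bar b]\|<\ep\quad(b\in\cF),\qquad \|v\bar p\|>1/2
\]
when $k$ is large. Lift $v$ to a contraction $v'\in B$, and let $(f_\lambda)$ be a quasicentral approximate unit of $J$. Then $y=v'(1-f_\lambda)$ lifts $v$, and it belongs to $Y(\cF,\ep)$ for large $\lambda$.
\end{proof}

\noindent The number $n$ depends on $\cF$ and $\ep$. We now use the nuclear dimension to bound it.

\begin{lemma}\label{lm:few}
For every $\cF$ and $\ep$ there are $z_0,\dots,z_m\in Y(\cF,\ep)$ such that
\[
\max_c\|\pi(z_cp)\|\ge\frac1{3(m+1)}
\]
for every admissible $\pi$.
\end{lemma}

\begin{proof}
Take $y_1,\dots,y_n$ as in Lemma~\ref{lm:many}, and take $(F_k,\psi_k,\varphi_k)$ as in Proposition~\ref{prop:WZ} (iv). For each simple summand $E$ of $F_k$, let $\psi_E\colon B\to E$ be the corresponding component of $\psi_k$, and choose an index $i(E)$ at which $\|\psi_E(y_ip)\|$ is largest. Put
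\[
\delta_k=\max_E\Big(\tfrac12\|\psi_E(p)\|-\|\psi_E(y_{i(E)}p)\|\Big).
\]

We show first that $\lim_\omega\delta_k\le0$. Let the maximum be attained at $E_k$. The maps $\psi_{E_k}$ induce a c.p.c.\ order zero map $\theta\colon B\to\prod_\omega E_k$, and
\[
\lim_\omega\delta_k=\tfrac12\|\theta(p)\|-\max_i\|\theta(y_ip)\| .
\]
We may assume that $\theta(p)\ne0$. Choose an irreducible representation $\sigma$ of $C^*(\theta(B))$ with $\|\sigma\theta(p)\|=\|\theta(p)\|$. Then $\sigma\theta=s\pi$ for a representation $\pi$ of $B$ and a number $s\in(0,1]$. Here $\pi$ is admissible and $s=\|\theta(p)\|$. So $\|\theta(y_ip)\|\ge s\|\pi(y_ip)\|>s/2$ for some $i$, as required.

Let $e_{c,i,k}$ be the sum of the units of those simple summands $E$ of $F_k^{(c)}$ for which $i(E)=i$. Define contractions
\[
z_{c,k}=\varphi_k\Big(\sum_{i=1}^n e_{c,i,k}\,\psi_k(y_i)\Big),\qquad c=0,\dots,m.
\]
Let $z_c\in B_\omega$ and $e_{c,i}\in\prod_\omega F_k$ be the classes of these sequences, and put $H_{c,i}=\varphi(e_{c,i}\psi(1))$. For fixed $c$, the elements $H_{c,1},\dots,H_{c,n}$ are pairwise orthogonal positive contractions, because $\varphi_k$ has order zero on $F_k^{(c)}$. By Lemma~\ref{lm:central} they commute with $B$, and $z_c=\sum_iH_{c,i}y_i$. Hence
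\[
z_c^2=\sum_iH_{c,i}^2y_i^2,\qquad [z_c,b]=\sum_iH_{c,i}[y_i,b].
\]
The terms in each sum are pairwise orthogonal, so $\|z_c^2\|<\ep$ and $\|[z_c,b]\|<\ep$ for $b\in\cF$. Thus $z_{c,k}\in Y(\cF,\ep)$ for all $k$ in some set belonging to $\omega$.

In the rest of the proof, $o(1)$ denotes a quantity that tends to $0$ along $\omega$ and does not depend on the representation. Lemma~\ref{lm:central} also gives
\begin{equation}\label{eq:zp}
\Big\|z_{c,k}\,p-\varphi_k\Big(\sum_i e_{c,i,k}\,\psi_k(y_ip)\Big)\Big\|=o(1).
\end{equation}
Let $\pi$ be admissible. Then $\|\pi\varphi_k\psi_k(p)\|\ge1-o(1)$, and $\pi\varphi_k$ is a sum of $m+1$ order zero maps. By \eqref{eq:blocks} there are an index $c$ and a simple summand $E$ of $F_k^{(c)}$ such that
\[
\|\pi\varphi_k(1_E)\|\,\|\psi_E(p)\|\ge\frac1{m+1}-o(1).
\]
By \eqref{eq:zp}, \eqref{eq:blocks} and the estimate on $\delta_k$,
\[
\|\pi(z_{c,k}p)\|\ge\|\pi\varphi_k(1_E)\|\,\|\psi_E(y_{i(E)}p)\|-o(1)\ge\frac1{2(m+1)}-o(1).
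\]
For a suitable $k$, the elements $z_{0,k},\dots,z_{m,k}$ therefore have the required properties.
\end{proof}

\noindent From now on we put $\gamma=1/(9(m+1)^3)$. If $z_0,\dots,z_m$ are as in Lemma~\ref{lm:few} and $x=(m+1)^{-1}\sum_cz_c^*z_c$, then $\nu(pxp)\ge\gamma$.

\begin{lemma}\label{lm:copies}
Let $T\ge1$. For every $\cF$ and $\ep$ there is a family $y=(y_{c,t})$ in $Y(\cF,\ep)$, indexed by $0\le c\le m$ and $1\le t\le T$, such that
\[
\|[y_{c,t},y_{d,s}]\|<\ep\quad\text{and}\quad\|[y_{c,t},y_{d,s}^*]\|<\ep\qquad\text{for }s<t,
\]
and such that $\nu\big(p\,x_1(y)\cdots x_T(y)\big)>\gamma^T-\ep$.
\end{lemma}

\begin{proof}
We use induction, starting from the empty family and the identity $\nu(p)=1$. Suppose that the elements with $t<T$ have been found. Put $w=p\,x_1(y)\cdots x_{T-1}(y)$, so that $\nu(w)>\gamma^{T-1}-\ep$.

Apply Lemma~\ref{lm:few} to an increasing sequence of finite sets with dense union, and to tolerances that tend to $0$. This gives contractions $z_{0,k},\dots,z_{m,k}$ that asymptotically commute with $B$ and satisfy $\|z_{c,k}^2\|\to0$. The elements $u_k=(m+1)^{-1}\sum_cz_{c,k}^*z_{c,k}$ satisfy $\nu(pu_kp)\ge\gamma$. It suffices to show that
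\begin{equation}\label{eq:mult}
\lim_\omega\nu(wu_k)\ge\gamma\,\nu(w),
\end{equation}
for then we can take $y_{c,T}=z_{c,k}$ for a suitable $k$.

Choose admissible $\pi_k$ with $\|\pi_k(wu_k)\|<\nu(wu_k)+1/k$. Let $\pi\colon B\to\prod_\omega\pi_k(B)$ be the induced map, and let $u$ be the class of $(\pi_k(u_k))$. Then $u$ commutes with $\pi(B)$, and $\|u\pi(p)\|\ge\gamma$. Choose an irreducible representation $\sigma$ of $C^*(u,\pi(B))$ with $\|\sigma(u\pi(p))\|\ge\gamma$. Then $\sigma(u)$ is a scalar which is at least $\gamma$, and $\sigma\pi$ is admissible. Hence $\|\pi(w)u\|\ge\gamma\,\nu(w)$, which is \eqref{eq:mult}.
\end{proof}

\begin{proposition}\label{prop:central}
For every $K\ge1$ there are sequences $(q_{1,k})_k,\dots,(q_{K,k})_k$ of positive contractions in $B$ such that
\begin{enumerate}
\item $q_{i,k}q_{j,k}=0$ whenever $i\ne j$,
\item $\lim_k\|[q_{j,k},b]\|=0$ for all $j$ and all $b\in B$,
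\item $\lim_\omega\nu(q_{j,k}p)=1$ for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T$ and $g_1,\dots,g_K$ be given by Proposition~\ref{prop:tensor} for $m$, $K$ and $\gamma$. Apply Lemma~\ref{lm:copies} to an increasing sequence of finite sets with dense union, and to tolerances that tend to $0$. Call the resulting families $y^{(k)}$, and put $q_{j,k}=g_j(h(y^{(k)}))$. Then (i) and (ii) hold.

Fix $j$, and choose admissible $\pi_k$ with $\|\pi_k(q_{j,k}p)\|<\nu(q_{j,k}p)+1/k$. In $C=\prod_\omega\pi_k(B)$, let $P$ and $y_{c,t}$ be the classes of $(\pi_k(p))$ and $(\pi_k(y_{c,t}^{(k)}))$. The projection $P$ commutes with the $y_{c,t}$. The family $(Py_{c,t})$ in the unital \Cs{} $PCP$ satisfies the three hypotheses of Proposition~\ref{prop:tensor}. Hence $\|g_j(h(y))P\|=1$, and this is (iii).
\end{proof}

\section{Comparison with infinite projections}\label{sec:comparison}

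\subsection*{The comparison theorem}

We can now trade divisibility for comparison. The point of the next result is that its conclusion does not involve the value of the nuclear dimension.

\begin{proposition}\label{prop:finite}
Let $B$ be a \Cs{} of finite nuclear dimension, let $p\in B$ be a properly infinite projection, and let $a\in B$ be positive. If $p$ lies in the ideal generated by $a$, then $p\precsim a$.
\end{proposition}

\begin{proof}
Write $p=\sum_{i=1}^Lr_i^*ar_i$. By Proposition~\ref{prop:WZ} (i), we may pass to a separable subalgebra that contains $p$, $a$, the $r_i$, and two partial isometries witnessing that $p$ is properly infinite. We may then adjoin a unit. So assume that $B$ is separable and unital, and put
\[
m=\dn(B),\qquad R=\sum_i\|r_i\|^2,\qquad \eta=\frac1{2R}.
\]

Take sequences $(q_{0,k}),\dots,(q_{m,k})$ as in Proposition~\ref{prop:central}, and put $a_{j,k}=q_{j,k}aq_{j,k}$. By approximate centrality,
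\[
\Big\|\sum_ir_i^*a_{j,k}r_i-q_{j,k}pq_{j,k}\Big\|\to0,\qquad
\Big\|\sum_ja_{j,k}-a^{1/2}\Big(\sum_jq_{j,k}^2\Big)a^{1/2}\Big\|\to0 .
\]
The first relation and Proposition~\ref{prop:central} (iii) give $\lim_\omega\nu(a_{j,k})\ge1/R$. We can therefore fix $k$ such that $\nu(a_{j,k})>\eta$ for all $j$, and such that the second norm above is less than $\eta$. Put $b_j=(a_{j,k}-\eta)_+$. The elements $a_{0,k},\dots,a_{m,k}$ are pairwise orthogonal, so
\[
\langle b_0\rangle+\cdots+\langle b_m\rangle=\Big\langle\Big(\sum_ja_{j,k}-\eta\Big)_+\Big\rangle\le\langle a\rangle .
\]
Since $\nu(a_{j,k})>\eta$, the projection $p$ lies in the ideal generated by $b_j$. Hence $\langle p\rangle\le L_j\langle b_j\rangle$ for some $L_j$. As $p$ is properly infinite, $(L_j+1)\langle p\rangle\le L_j\langle b_j\rangle$. Theorem~\ref{thm:Robert} now gives $\langle p\rangle\le\sum_j\langle b_j\rangle\le\langle a\rangle$.
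\end{proof}

\begin{theorem}\label{thm:local}
Let $A$ be a \Cs{} with locally finite nuclear dimension, let $p\in A$ be a properly infinite projection, and let $a\in A$ be positive. If $p$ lies in the ideal generated by $a$, then $p\precsim a$.
\end{theorem}

\begin{proof}
Choose $x\in M_{1,2}(A)$ with $x^*px=p\oplus p$. Choose $\eta>0$ and $r_1,\dots,r_L\in A$ with $p=\sum_ir_i^*(a-\eta)_+r_i$. Approximate all of these elements from a subalgebra $B$ of finite nuclear dimension. If the approximation is close enough, then functional calculus gives a projection $p'\in B$, a positive element $a'\in B$, and elements $x'\in M_{1,2}(B)$ and $r_i'\in B$, such that $\|p-p'\|<1$, $\|a-a'\|<\eta$, and
\[
\|x'^*p'x'-p'\oplus p'\|<1,\qquad\Big\|\sum_ir_i'^*(a'-\eta)_+r_i'-p'\Big\|<1 .
\]
So $p'$ is properly infinite in $B$, and it lies in the ideal of $B$ generated by $(a'-\eta)_+$. By Proposition~\ref{prop:finite},
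\[
p\sim p'\precsim(a'-\eta)_+\precsim a.\qedhere
\]
\end{proof}

\subsection*{Simple $C^*$-algebras}

\begin{corollary}\label{cor:dichotomy}
A simple \Cs{} with locally finite nuclear dimension is either stably finite or purely infinite.
\end{corollary}

\begin{proof}
Suppose that $A$ is not stably finite. Then some $M_n(A)$ contains an infinite projection $p$, which is properly infinite by simplicity, \cite{Cun}. Every non-zero positive $a\in A$ is full in $M_n(A)$, so $p\precsim a$ by Theorem~\ref{thm:local}. Hence $\overline{aAa}$ contains a projection that is equivalent to $p$.
\end{proof}

\begin{corollary}\label{cor:simple}
There is a separable, simple, unital, nuclear \Cs{} that does not have locally finite nuclear dimension.
\end{corollary}

\begin{proof}
By \cite[Theorem 6.10 and Corollary 7.1]{Ror}, there is a separable, simple, unital, nuclear \Cs{} that is neither stably finite nor purely infinite.
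\end{proof}

\begin{remark}
Kirchberg algebras have finite nuclear dimension, \cite{MS}. So for separable simple \Cs s that contain an infinite projection, locally finite nuclear dimension is equivalent to finite nuclear dimension. Villadsen's algebras show that this is false in the stably finite case.
\end{remark}

\subsection*{Properly infinite $C^*$-algebras}

\begin{corollary}\label{cor:propinf}
Let $A$ be a unital \Cs{} with locally finite nuclear dimension.
\begin{enumerate}
\item If some $M_n(A)$ is properly infinite, then so is $A$. In particular, $A$ is properly infinite if it has no tracial state.
\item If $A$ is properly infinite, then $A$ is $K_1$-injective.
\end{enumerate}
\end{corollary}

\begin{proof}
(i). We may assume that $n\ge2$. Theorem~\ref{thm:local}, applied to the unit of $M_n(A)$ and the full element $1_A\oplus0$, gives $n\langle1_A\rangle\le\langle1_A\rangle$.

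Suppose that $A$ has no tracial state. Since $A$ is nuclear, it has no normalized quasitrace either, by Haagerup's theorem, \cite{Haa}. Some matrix algebra over $A$ is then properly infinite, see \cite[Theorem 1.7]{BR}.

(ii). Let $v\in A$ be a unitary with trivial class in $K_1(A)$. By \cite[Lemma 2.4]{BRR}, $\mathrm{diag}(v,1)$ is homotopic to the unit of $M_2(A)$. By \cite[Example 4.5 and Proposition 4.7]{BRR}, there is then a projection $q\in C(\T,M_2(A))$, with $q(t)\sim1_A$ for all $t$, such that $v$ is homotopic to $1_A$ if and only if $q$ is properly infinite.

The projection $q$ is full, and the unit $1$ of $C(\T,M_2(A))$ is properly infinite. Theorem~\ref{thm:local} gives $1\precsim q$, whence $2\langle q\rangle\le2\langle1\rangle\le\langle1\rangle\le\langle q\rangle$.
\end{proof}

\section{An example of type I}\label{sec:typeI}

The obstruction in the previous section requires infinite projections. We turn to a stably finite example, in which the obstruction is topological.

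\begin{example}\label{ex:typeI}
Let $X$ be the compact metrizable space of Borel probability measures on $\T$. For $\mu\in X$ put $H_\mu=L^2(\T,\mu)$. Let $u_\mu$ be multiplication by $z$ on $H_\mu$, and let $p_\mu$ be the projection onto the constant functions. Let $A$ be the sub-\Cs{} of $\prod_{\mu\in X}B(H_\mu)$ generated by the unitary $u=(u_\mu)$ and the projection $p=(p_\mu)$.
\end{example}

\begin{lemma}\label{lm:structure}
The map $g\mapsto(g(\mu)p_\mu)_{\mu\in X}$ is an isomorphism from $C(X)$ onto $pAp$. The \Cs{} $A$ is of type I and is residually finite dimensional.
\end{lemma}

\begin{proof}
For $f\in C(\T)$, the element $pf(u)p$ is the image of the function $\mu\mapsto\int f\,d\mu$. These elements generate $pAp$, and by the Stone--Weierstrass theorem these functions generate $C(X)$. This proves the first claim.

The ideal $I$ generated by $p$ is Morita equivalent to $C(X)$, and $A/I$ is generated by a single unitary. Both are of type I, and hence so is $A$.

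Let $a\in A$ be non-zero. Choose $\mu\in X$ and $f\in C(\T)$ such that $a_\mu f\ne0$ in $H_\mu$. The function $\lambda\mapsto\|a_\lambda f\|^2$ on $X$ corresponds to $pf(u)^*a^*af(u)p$, so it is continuous. It is therefore non-zero at some finitely supported measure $\lambda$, and $H_\lambda$ is finite dimensional.
\end{proof}

\noindent Let $X_n\subseteq X$ be the compact set of measures that are supported on at most $n$ points. Equivalently, $\mu\in X_n$ if and only if $\dim(H_\mu)\le n$. The next lemma is classical, \cite{Car}, and we include its short proof.

\begin{lemma}[Carath\'eodory]\label{lm:sphere}
The space $X_n$ is homeomorphic to $S^{2n-1}$.
\end{lemma}

\begin{proof}
Define $M\colon X\to\C^n$ by $M(\mu)=(\int z\,d\mu,\dots,\int z^n\,d\mu)$. The image $M(X)$ is compact and convex. It contains a neighbourhood of $0$, as one sees from densities that are trigonometric polynomials close to $1$. Its boundary is thus homeomorphic to $S^{2n-1}$.

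By the supporting hyperplane theorem, $M(\mu)$ is a boundary point if and only if $\int P\,d\mu=0$ for some non-zero trigonometric polynomial $P\ge0$ of degree at most $n$. Such a $P$ has at most $n$ zeros on $\T$, so in that case $\mu\in X_n$. Conversely, if $\mu$ has support $\{z_1,\dots,z_k\}$ with $k\le n$, then we can take $P=\prod_j|z-z_j|^2$. In the latter case, any measure $\lambda$ with $M(\lambda)=M(\mu)$ satisfies $\int P\,d\lambda=0$, so it is supported on $\{z_1,\dots,z_k\}$. Polynomial interpolation then gives $\lambda=\mu$. Thus $M$ restricts to a continuous bijection from $X_n$ onto the boundary of $M(X)$.
\end{proof}

\begin{theorem}\label{thm:typeI}
Let $A$, $u$ and $p$ be as in Example~\ref{ex:typeI}. If $B\subseteq A$ is a sub-\Cs{} with $\mathrm{dist}(u,B)<1$ and $\mathrm{dist}(p,B)<1/2$, then $\dn(B)=\infty$. Thus $A$ is a separable, unital, residually finite dimensional \Cs{} of type I that does not have locally finite nuclear dimension.
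\end{theorem}

\begin{proof}
Choose $b\in B$ with $\|b-u\|<1$. The segment from $u$ to $b$ consists of invertible elements of $A$. Hence $1\in B$, and $b|b|^{-1}$ is a unitary in $B$ that is homotopic to $u$ in $A$. Next, choose a self-adjoint $a\in B$ with $\|a-p\|<1/2$. No element of the segment from $p$ to $a$ has $1/2$ in its spectrum. Hence $B$ contains a projection that is homotopic to $p$ in $A$. This projection has the form $wpw^*$, where $w$ is a unitary in $A$ that is homotopic to $1$. Upon replacing $B$ with $w^*Bw$, we may assume that $p\in B$, and that there is a continuous path $(v_t)_{t\in[0,1]}$ of unitaries in $A$ with $v_0=u$ and $v_1\in B$.

Let $\Phi_t(\mu)\in X$ be the spectral measure of the unitary $(v_t)_\mu$ with respect to the constant function $1\in H_\mu$. Under the identification $pAp=C(X)$ we have
\begin{equation}\label{eq:spectral}
\big(pf(v_t)p\big)(\mu)=\int f\,d\Phi_t(\mu),\qquad f\in C(\T).
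\end{equation}
It follows that $(t,\mu)\mapsto\Phi_t(\mu)$ is continuous. Clearly $\Phi_0$ is the identity map. A unitary on a Hilbert space of dimension at most $n$ has at most $n$ eigenvalues, so $\Phi_t(X_n)\subseteq X_n$ for all $t$ and $n$. By Lemma~\ref{lm:sphere}, the map $\Phi_1\colon X_n\to X_n$ is therefore not null-homotopic.

The algebra $pBp$ is a unital subalgebra of $C(X)$. So $pBp=C(Y)$, where $Y$ is a compact metrizable space and the inclusion is induced by a continuous surjection $r\colon X\to Y$. For $t=1$, the functions in \eqref{eq:spectral} belong to $pBp$. Hence $\Phi_1=\Phi'\circ r$ for a continuous map $\Phi'\colon Y\to X$. The map
\[
\Phi'\colon r(X_n)\to X_n\cong S^{2n-1}
\]
is not null-homotopic, since its composition with $r$ is not. Every map from a compact metrizable space of dimension less than $2n-1$ into $S^{2n-1}$ is null-homotopic, \cite[Chapter VI]{HW}. Thus $\dim(Y)\ge\dim(r(X_n))\ge2n-1$ for every $n$. By Proposition~\ref{prop:WZ} (i) and (ii), $\dn(B)\ge\dn(pBp)=\infty$.
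\end{proof}

\noindent Finite nuclear dimension is preserved by extensions, \cite[Section 2]{WZ}. Its local version behaves differently.

\begin{corollary}
There is an extension $0\to I\to A\to A/I\to0$ of separable \Cs s in which $I$ and $A/I$ have locally finite nuclear dimension, while $A$ does not.
\end{corollary}

\begin{proof}
Let $A$ be as in Example~\ref{ex:typeI}, and let $I$ be the ideal generated by $p$. The quotient $A/I$ is commutative. Put $e_n=\sum_{|j|\le n}u^jpu^{-j}$. Then $(e_n)_\mu$ has rank at most $2n+1$ for all $\mu$, so $\overline{e_nAe_n}$ is subhomogeneous. These algebras increase, and their union is dense in $I$, because $I$ is the closed linear span of the sets $u^j(pAp)u^{-l}$. So $I$ has locally finite nuclear dimension by \cite{NW}.
\end{proof}

\noindent The proof of Theorem~\ref{thm:typeI} depends on $pAp$ being commutative, and the proof of Corollary~\ref{cor:simple} depends on an infinite projection. Neither argument applies to the following case.

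\begin{question}\label{q:open}
Does every separable, simple, stably finite, nuclear \Cs{} have locally finite nuclear dimension?
\end{question}

\end{document}
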